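\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

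\title[Landau's criterion for the GP equation]
{Landau's criterion for the Gross--Pitaevskii equation with Dirichlet boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Landau's criterion for a ball moving through a three-dimensional Gross--Pitaevskii fluid, with the Dirichlet condition on its surface and Newton's law for its centre. For every solution of finite energy, the mean velocity of the ball over long time intervals is asymptotically no larger than the speed of sound. No smallness is assumed, the statement is uniform in the semiclassical parameter $\e$, and the bound is optimal. The same holds for a particle coupled to the fluid by a repulsive potential. The main difficulty is that nothing is known about the fluid or the path beyond the energy bound. We also show that a ball or a disc towed along a channel feels a positive mean drag, uniformly as $\e\to0$, in an explicit range of speeds which begins below the speed of sound. At the subsonic speeds of this range it produces phase slips at a mean rate at least of order $1/\e$.
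\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the motion of a spherical body through a Gross--Pitaevskii (GP) fluid. Let $X(t)$ be the centre of the body, $V=\dot X$ its velocity, and $y=x-X(t)$. The wave function solves
\begin{equation}\label{GP}
\begin{cases}
i\e(\p_t-V\cdot\na)\Psi+\dfrac{\e^2}{2}\Delta\Psi=(|\Psi|^2-1+W)\Psi&\text{in }\Omega=\{|y|>a\},\\[1mm]
\Psi=0\quad\text{for }|y|\le a,\qquad |\Psi|\to1\quad\text{as }|y|\to\infty .
\end{cases}
\end{equation}
Here $0<\e\le1$, $a\ge0$, and $W\in C^2_c$ is radial and nonincreasing. We assume that $a>0$ or $W\not\equiv0$. The main case is the impenetrable ball, $a>0$ and $W=0$. When $a=0$ there is no boundary condition and the body is a tracer particle. With $\nu=y/a$, the force exerted by the body on the fluid is
\begin{equation}\label{force}
F=\frac{\e^2}{2}\int_{|y|=a}|\p_\nu\Psi|^2\nu-\int|\Psi|^2\na W\,dy .
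\end{equation}
The body is either \emph{free}, with mass $M>0$ and $M\dot V=-F$, or \emph{towed}, with $V=Ue_1$ for a constant $U>0$. By a Galilean transformation, the towed body is a fixed obstacle in a stream of velocity $u^\infty=-Ue_1$.

Away from the body, the Madelung transform $\Psi=\sqrt\rho\,e^{i\varphi/\e}$, $u=\na\varphi$, gives in the variables $(t,x)$
\[
\p_t\rho+\dive(\rho u)=0,\qquad
\p_tu+u\cdot\na u+\na\rho=\frac{\e^2}{2}\na\frac{\Delta\sqrt\rho}{\sqrt\rho}.
\]
For $\e=0$ this is the compressible Euler system, and the speed of sound in the fluid at rest is $1$. Small waves obey Bogoliubov's dispersion relation
\[
\omega_\e(\xi)=|\xi|\sqrt{1+\e^2|\xi|^2/4}.
\]
The basic question on a superfluid passing an obstacle is when the obstacle meets friction. Landau \cite{La} observed that a body of velocity $V$ can emit such a wave only if $V\cdot\xi=\omega_\e(\xi)$, which has nonzero solutions exactly when $|V|>1$. His criterion predicts that supersonic motion cannot last; see \cite{AP} for the drag given by perturbation theory. For a large obstacle, the simulations of Frisch, Pomeau and Rica \cite{FPR} show drag and emission of vortices already at subsonic speeds. See \cite{PNB} for the Dirichlet condition and \cite{Ha} for dimension one.

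The rigorous theory of the semiclassical limit describes the fluid while the Euler flow is smooth. It was developed by Grenier \cite{Gre} in the whole space, and by Lin and Zhang \cite{LZ} and Chiron and Rousset \cite{CR} for the Neumann condition. Gui and Zhang \cite{GZ}, motivated by the obstacle problem, justified the boundary layer expansion for small data in a half-space with the Dirichlet condition $\Psi=1$. For the Euler--Korteweg system see \cite{AC,AV}. These results do not reach the question of friction, which concerns long times and flows in which the Euler system forms shocks.

Two other lines of work come closer to it. The first deals with steady solutions. Gravejat \cite{Gra} proved that the GP equation has no nonconstant supersonic travelling wave of finite energy, and Mari\c s \cite{Ma} extended this to other nonlinearities and to a class of potentials. Lin and Wei \cite{LW} constructed steady subsonic flows past an obstacle, and pointed out that the onset of dissipation has no proof. The absence of a vortex-free steady flow does not settle the dynamics. The solution could approach a periodic or chaotic state, or a steady wake of the kind computed in \cite{GVC}. The second line deals with the free tracer particle, proposed as a Hamiltonian model of friction in \cite{FGS}. Fr\"ohlich and Gang \cite{FG} proved deceleration to the speed of sound in the Bogoliubov limit, where the equation of the fluid is \emph{linear}; see also L\'eger \cite{Le}. To our knowledge, there is no corresponding result for the nonlinear equation, even for weak coupling.

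Here we prove Landau's criterion for the nonlinear system in $\R^3$ and for all data of finite energy. A free body always satisfies
\[
\limsup_{T\to\infty}\ \sup_{t\ge0}\frac{|X(t+T)-X(t)|}{T}\le1,
\]
uniformly in $\e$, and the constant $1$ is optimal. We also prove a permanent subsonic drag, of the kind seen in \cite{FPR}, for a body towed along a periodic channel. For instance, if a disc occupies half the width of the channel, $\frac12<U<1$ and $\e$ is small, then every solution has a positive mean drag and undergoes phase slips indefinitely.

\medbreak
We use the following notation. The function $\Psi$ is extended by zero to the ball, and integrals in $y$ include the ball. For a symmetric matrix $S$ we write $S(\xi,\xi)=\xi\cdot S\xi$, and inequalities between such matrices are meant as quadratic forms. The Hessian in space is $\na^2$, and $\na_{t,x}$ is the space-time gradient. Constants $C$ may change from line to line.

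\section{Formal analysis and the steady case}

Set
\[
\rho=|\Psi|^2,\quad q=\rho-1,\quad j=\e\im(\bar\Psi\na\Psi),\quad
\TT=\e^2\re(\na\Psi\otimes\na\bar\Psi)+\tfrac12q^2\,\Id .
\]
For a smooth solution, the laws of mass and momentum can be written in the whole space, ball included, as
\begin{equation}\label{hydro}
\begin{cases}
(\p_t-V\cdot\na)q+\dive j=0,\\
(\p_t-V\cdot\na)j+\na\bigl(q-\frac{\e^2}{4}\Delta q\bigr)+\dive\TT=y\,\mu .
\end{cases}
\end{equation}
Here $y\,\mu$ is the density of the force \eqref{force}, so that $\mu$ is a nonnegative measure. This is the linear system of sound waves with two sources, and both have a sign: $\TT\ge0$ and $\mu\ge0$. The energy of the fluid is
\[
E=\int\Bigl(\frac{\e^2}{2}|\na\Psi|^2+\frac12q^2+W\rho\Bigr)dy .
\]
Since $|\Psi|\le1+|q|$, we have
\begin{equation}\label{basic}
\int\tr\TT\le3E,\qquad |j|\le\e|\na\Psi|+\e|\na\Psi||q|,\qquad \int\e|\na\Psi||q|\le E .
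\end{equation}

For steady motion these signs are enough. The next lemma is the Fourier argument of Gravejat \cite{Gra} and Mari\c s \cite{Ma}, written for measures.

\begin{lem}\label{steady}
Let $d\ge2$ and $V=Ue_1$ with $U>1$. Then \eqref{hydro} has no time-independent distributional solution on $\R^d$ in which $q\in L^2$, $\mu\ge0$ is a compactly supported measure, and $\TT\ge0$ is a finite measure with positive definite total mass.
\end{lem}

\begin{proof}
Eliminating $j$ and taking the Fourier transform gives
\[
\bigl(U^2\xi_1^2-\omega_\e(\xi)^2\bigr)\hat q(\xi)
=\int e^{-iy\cdot\xi}\,d\TT(\xi,\xi)+i\int(y\cdot\xi)e^{-iy\cdot\xi}\,d\mu .
\]
The right side is continuous, and its real part is positive for small $\xi\ne0$. Since $U>1$, the set $\{U\xi_1=\omega_\e(\xi)\}$ contains pieces of smooth hypersurface arbitrarily close to the origin. Near such a piece $\hat q$ is not square integrable, a contradiction.
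\end{proof}

For a free body the source follows an unknown path, so no frame makes the problem stationary. Moreover, $\TT$ is only bounded in $L^1$. Vortices or other structures far from the body could in principle absorb the sound that it emits. Our main task is to exclude this using the energy bound alone.

\section{The main results and a sketch of the proof}

The fluid occupies $\DD=\R^d$ or the channel $\DD=\R\times(\R/\ell\Z)^{d-1}$, where $d\in\{2,3\}$. In the channel we take $W=0$ and $\ell>2a$. Let $R_0$ be the larger of $a$ and the radius of the support of $W$.

\begin{defi}
Let $V\in L^\infty_{\rm loc}([0,\infty))$. A finite energy solution of \eqref{GP} is a weakly continuous map $\Psi:[0,\infty)\to H^1_{\rm loc}(\DD)$ which vanishes on the ball, has locally bounded energy $E(t)$, and satisfies the equation in distributions on $(0,\infty)\times\Omega$.
\end{defi}

The formal structure survives at this regularity, as we show in Section \ref{sec-force}.

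\begin{prop}\label{P1}
Every finite energy solution satisfies \eqref{hydro} in distributions on $(0,\infty)\times\DD$, with $\mu=\mu_b+\rho w$. Here $w\ge0$ is defined by $\na W=-w\,y$, and $\mu_b\ge0$ is a Radon measure carried by $\{|y|=a\}$, equal to zero if $a=0$.
\end{prop}

For $\chi\in C_c^\infty(\DD)$ equal to $1$ near $\{|y|\le R_0\}$, define the impulse delivered to the fluid by
\begin{equation}\label{impulse}
I(t)=\Bigl[\int\chi j\,dy\Bigr]_0^t+\int_0^t\!\!\int\Bigl(j\,V\cdot\na\chi-q\na\bigl(\chi-\tfrac{\e^2}{4}\Delta\chi\bigr)-\TT\na\chi\Bigr)dy\,ds .
\end{equation}
This function is continuous, and Proposition \ref{P1} gives $\dot I=\int y\,\mu(t,dy)$. Hence it does not depend on $\chi$. For smooth solutions, $\dot I=F$.

\begin{defi}
A finite energy solution is called free if, for all $t\ge0$,
\[
MV(t)=MV_0-I(t),\qquad E(t)+\tfrac M2|V(t)|^2\le E(0)+\tfrac M2|V_0|^2 .
\]
The last quantity is its total energy. The solution is called towed if $V=Ue_1$ and $E(t)\le E(0)+UI_1(t)$ for all $t\ge0$.
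\end{defi}

Smooth decaying solutions satisfy these relations with equality. Existence is proved in Appendix \ref{app}. Uniqueness will not be needed.

\begin{prop}\label{P2}
Let $\Psi_0\in1+H^1(\DD)$ vanish on the ball. For every $V_0$ there is a free solution with initial value $\Psi_0$, and for every $U>0$ there is a towed one.
\end{prop}

We now take $\DD=\R^3$. By a \emph{sound wave} we mean a function
\begin{equation}\label{wave}
\phi(t,x)=\re\int e^{i(x\cdot\xi-t\omega_\e(\xi))}g(\xi)\,d\xi,\qquad g\in C_c^\infty(\R^3\setminus\{0\};\mathbb C).
\end{equation}
It solves $\p_t^2\phi=\Delta\phi-\frac{\e^2}{4}\Delta^2\phi$. Given a matrix-valued measure $S(dt,dy)$, a matrix-valued function $Q(t)$ and a test function $\zeta(t)$, put
\begin{equation}\label{B}
\begin{split}
\cB(\zeta,\phi)={}&\int\zeta(t)\,\na^2\phi(t,X(t)+y):dS\\
&+M\int\zeta(t)\bigl(Q:\na^2\phi-\p_t^2\phi\bigr)(t,X(t))\,dt .
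\end{split}
\end{equation}
The next proposition, proved in Section \ref{sec-virial}, contains everything that the proof of the speed limit uses about the equation.

\begin{prop}\label{P3}
Consider a free solution in $\R^3$ with total energy at most $\cE$, and let $Q=V\otimes V$. There are a measure $S\ge0$ and a constant $\Lambda=\Lambda(\cE,M,a,W)$ such that
\begin{gather}
V\otimes V\le Q\le\Lambda\,\Id,\qquad \tr S\bigl((t,t+2)\times\R^3\bigr)\le\Lambda,\label{Ha}\\
\int_{|y|\le\Lambda}\zeta\,dS\ge\Lambda^{-1}\Bigl(\int\zeta\,dt\Bigr)\Id,\label{Hb}\\
|\cB(\zeta,\phi)|\le\Lambda\int|\zeta'(t)|\,\|\na_{t,x}\phi(t)\|_{L^2\cap L^\infty}\,dt,\label{Hc}
\end{gather}
for all $t\ge1$, all $0\le\zeta\in C_c^\infty((1,\infty))$ and all sound waves $\phi$.
\end{prop}

We apply \eqref{Hc} to a sum of long waves centred along the path itself. Fix a nonzero radial function $0\le h\in C_c^\infty(\{1<|\xi|<2\})$. For $\delta\ge0$ let
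\[
\Phi_\delta(t,x)=-\int\cos\bigl(x\cdot\xi-t\omega_\delta(\xi)\bigr)h(\xi)\,d\xi .
\]
In Section \ref{sec-waves} we prove that such waves do not pile up when their centres are supersonically separated.

\begin{prop}\label{P4}
Let $0<\gamma<1$, $A\ge1$ and $G\subset\Z$. Suppose that the points $X_k\in\R^3$ satisfy
\begin{equation}\label{sep}
|X_k-X_l|\ge(1+2\gamma)|k-l|-A\qquad(k,l\in G).
\end{equation}
For $\e\in[0,1]$ consider the sound waves
\begin{equation}\label{phik}
\phi_k(t,x)=L\,\Phi_{\e/L}\Bigl(\frac{t-k}{L},\frac{x-X_k}{L}\Bigr).
\end{equation}
There are $C=C(\gamma)$ and $L_0=L_0(\gamma,A)$ such that, for $L\ge L_0$ and every finite $G'\subset G$,
\begin{gather}
\sup_{t,x}\sum_{k\in G}|\na^2_{t,x}\phi_k(t,x)|\le C,\label{sum1}\\
\sup_t\Bigl\|\sum_{k\in G'}\na_{t,x}\phi_k(t)\Bigr\|_{L^2\cap L^\infty}\le CL^2|G'|^{1/2}.\label{sum2}
\end{gather}
\end{prop}

These two propositions lead to the main result, proved in Section \ref{sec-landau}.

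\begin{thm}\label{main}
Let $\DD=\R^3$ and fix $M$, $a$ and $W$. For all $\cE,\eta>0$ there is $T_0$ with the following property. For every $\e\in(0,1]$, every free solution with total energy at most $\cE$ satisfies
\[
|X(t)-X(s)|\le(1+\eta)|t-s|\qquad\text{whenever }s,t\ge0,\ |t-s|\ge T_0 .
\]
In particular $\limsup_{t\to\infty}|X(t)|/t\le1$, whatever the initial velocity.
\end{thm}

The proof goes as follows. If the statement fails, averaging in time produces an ergodic random path with supersonic mean velocity. A set of times of positive density then satisfies \eqref{sep}. By \eqref{Hc} and \eqref{sum2}, the waves centred at these times have zero mean pairing with the sources. By \eqref{sum1}, we may let $L\to\infty$ under the expectation. In this limit the path becomes straight and the sources collapse to a point, so the pairing is positive.

Testing a fluid equation against solutions of the wave equation, and using the sign of the nonlinear terms, is the method of Sideris \cite{Si}. For linear fields, the idea that finite energy forces the sources not to radiate is used in \cite{KSK}. The construction of $S$ is that of Irving and Kirkwood \cite{IK}.

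Without a body, the same proof extends Gravejat's theorem from travelling waves to arbitrary persistent defects, steady or not.

\begin{cor}\label{defect}
Let $\Psi(t,x)$ be a solution of the GP equation in $\R^3$, with no body and with bounded energy. Let $X$ be a $C^1$ path with bounded speed such that $\inf_{t\ge0}\int_{|x-X(t)|\le1}(|\Psi|^2-1)^2dx>0$. Then $\limsup_{t\to\infty}|X(t)|/t\le1$.
\end{cor}

The subsonic half of the criterion follows from the usual energy--momentum argument.

\begin{thm}\label{sub}
Let $\DD=\R^3$ and $|V_0|<1$. There is $c_0=c_0(\e,M,|V_0|)>0$ such that every free solution with $E(0)\le c_0$ satisfies
\[
M|V(t)-V_0|^2\le4E(0)\qquad\text{for all }t\ge0 .
\]
\end{thm}

The datum $\Psi_0=\min\{1,(|y|-a)_+/a\}$, or $\Psi_0=1$ if $a=0$, has $E(0)\le C(a+a^3)+\|W\|_{L^1}$. Thus a small enough body stays arbitrarily close to any given subsonic velocity forever. The speed $1$ in Theorem \ref{main} is therefore the best bound valid for all bodies.

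Finally we consider towed bodies. To count phase slips in the channel, let $0<\lambda<1$ and put
\[
u_\lambda=\frac{j}{\max(\rho,\lambda^2)}=\frac{\e}{\pi\lambda^2}\int_{|z|<\lambda}\im\frac{\na\Psi}{\Psi-z}\,d^2z .
\]
Fix $\chi_1\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$, and set
\begin{equation}\label{slips}
N_\lambda(t)=\lim_{R\to\infty}\frac{1}{2\pi\e\ell^{d-1}}\Bigl[\int\chi_1(y_1/R)\,u_\lambda\cdot e_1\,dy\Bigr]_0^t .
\end{equation}
The limit is shown to exist in Section \ref{sec-towed}. When $\Psi\to1$ at both ends of the channel, $N_\lambda$ is the increase of the winding number of $y_1\mapsto\Psi(t,y_1,y')$ around $z$, averaged over $y'$ and over $|z|<\lambda$. This winding number changes only when $\Psi$ passes through the value $z$.

\begin{thm}\label{towed}
Let $W=0$, $a>0$ and $d\in\{2,3\}$.

{\rm(i)} If $\DD=\R^d$ and $U>1$, every towed solution satisfies $T^{-1}\int_0^TE\,dt\to\infty$ as $T\to\infty$. In particular, the work $UI_1(t)$ done against the drag is unbounded.

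{\rm(ii)} Let $\DD$ be the channel, and let $b\in(0,1)$ be the fraction of the section $\{y_1=0\}$ occupied by the body. Assume that
\begin{equation}\label{choke}
\tfrac32U^{4/3}>(1-b)^{1/3}\bigl(U^2+\tfrac12\bigr).
\end{equation}
There are $c,\e_0>0$, depending only on $U,a,\ell,d$, such that for $\e\le\e_0$ and $T\ge1$ every towed solution satisfies
\begin{equation}\label{drag}
\frac1T\int_0^TE\,dt\ge cT,\qquad \frac UT\int_0^TI_1\,dt\ge cT-E(0).
\end{equation}
If moreover $U<\lambda<1$, then
\begin{equation}\label{sliprate}
\frac{2\pi\e\ell^{d-1}}{T}\int_0^TN_\lambda\,dt\ge\Bigl(\frac1U-\frac1\lambda\Bigr)cT-\frac2UE(0).
\end{equation}
\end{thm}

For every $b$, condition \eqref{choke} holds on an open interval around $U=1$. Its lower endpoint equals $\frac12$ when $b=\frac12$, and tends to $0$ as $b\to1$. The mechanism is the classical choking of a nozzle. The passage from drag to phase slips is a form of the Josephson--Anderson relation \cite{An,Ey}.

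\begin{rmk}
Theorem \ref{main} concerns the mean velocity and gives no explicit value of $T_0$. Unlike the results for a linear field, it does not assert that $V(t)$ converges. Its proof uses the three-dimensional decay of sound waves. We do not claim that \eqref{choke} is the exact threshold in a channel. The quantity $N_\lambda$ detects cores where $|\Psi|<\lambda$, rather than exact zeros.
\end{rmk}

\section{The force exerted by the body}\label{sec-force}

\begin{proof}[Proof of Proposition \ref{P1}]
Write the equation as
\[
i\e\p_t\Psi+\tfrac{\e^2}{2}\Delta\Psi=f,\qquad f=(q+W)\Psi+i\e V\cdot\na\Psi .
\]
Since $d\le3$, we have $f\in L^\infty_{\rm loc}(L^2_{\rm loc})$. Let $v$ and $g$ be the mollifications of $\Psi$ and $f$ in time. They satisfy the same linear equation, and $\p_tv\in H^1_{\rm loc}$. Elliptic regularity gives $v\in H^2_{\rm loc}(\overline\Omega)$, with $v=0$ on $\p\Omega$. As the mollification is removed, $v\to\Psi$ in $L^2_{\rm loc}(H^1_{\rm loc})$ and $g\to f$ in $L^2_{\rm loc}$.

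We have $\p_t|v|^2+\dive j(v)=2\e^{-1}\im(\bar vg)$ in all of $\DD$, because $j(v)$ vanishes on $\p\Omega$. The right side tends to $V\cdot\na\rho$, which gives the first equation of \eqref{hydro}.

For $Y\in C_c^\infty(\DD;\R^d)$, the operator $\cS_Y=Y\cdot\na+\frac12\dive Y$ is skew-symmetric, and $\int j(v)\cdot Y=\e\im\int\bar v\,\cS_Yv$. Therefore
\[
\frac{d}{dt}\int j(v)\cdot Y=2\re\int_\Omega\bigl(\bar g-\tfrac{\e^2}{2}\Delta\bar v\bigr)\cS_Yv .
\]
On $\p\Omega$ we have $\na v=(\p_\nu v)\nu$, and $\nu$ points into $\Omega$. Integration by parts gives
\begin{equation}\label{rellich}
\begin{split}
\frac{d}{dt}\int j(v)\cdot Y={}&\int\Bigl(\e^2\na Y:\re(\na v\otimes\na\bar v)+\frac{\e^2}{4}\na|v|^2\cdot\na\dive Y\Bigr)\\
&+2\re\int\bar g\,\cS_Yv+\frac{\e^2}{2}\int_{\p\Omega}|\p_\nu v|^2\,Y\cdot\nu .
\end{split}
\end{equation}
We read this as an identity between space-time distributions. Every term except the last converges. The last is $y\,\mu_v$, where $\mu_v\ge0$ is carried by $\{|y|=a\}$. Hence $\mu_v=a^{-2}y\cdot(y\,\mu_v)$ converges to a nonnegative distribution, that is, to a measure $\mu_b$. Finally,
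\[
2\re\int\bar f\,\cS_Y\Psi=\int\Bigl(\bigl(q+\tfrac12q^2\bigr)\dive Y-\rho\,Y\cdot\na W-j\cdot(V\cdot\na)Y\Bigr).
\]
Indeed, this follows by integration by parts when $\Psi$ is smooth on $\DD$, and both sides are continuous on $H^1_{\rm loc}$. Substitution in the limit of \eqref{rellich} gives the second equation of \eqref{hydro}.
\end{proof}

\section{A virial identity for the coupled system}\label{sec-virial}

\begin{proof}[Proof of Proposition \ref{P3}]
\noindent{\bf Step 1.} The total stress.

Define a measure $\sigma\ge0$, supported in $\{|y|\le R_0\}$, by
\[
\int f\,d\sigma=\int\!\!\int_0^1f(t,\tau y)\,y\otimes y\,d\tau\,d\mu(t,y),
\]
and put $S=\TT\,dy\,dt+\sigma$. The energy inequality gives $|V|^2\le2\cE/M$ and $E\le\cE$. Test the momentum equation with $\zeta(t)\chi(y)y$. Here $\chi$ is as in \eqref{impulse}, and $\zeta$ is a translate of a fixed nonnegative cutoff, equal to $1$ on the given interval of length $2$. By \eqref{basic}, we obtain $\int\zeta|y|^2d\mu\le C$, uniformly in $\e\le1$. This proves \eqref{Ha}.

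If $a>0$, then $\TT=\frac12\Id$ in the ball, which gives \eqref{Hb}. If $a=0$, then $w\not\equiv0$. For a unit vector $n$ put $w_n=w\,(y\cdot n)^2$. For every $\rho\ge0$,
\[
\tfrac12(\rho-1)^2+\rho\,w_n\ge\tfrac12\min(1,w_n).
\]
The integral of the right side is positive, and is independent of $n$ because $w$ is radial. So \eqref{Hb} holds in this case too.

\smallskip
\noindent{\bf Step 2.} The identity.

Test the two equations of \eqref{hydro} with $-\p_t\phi$ and $\na\phi$, evaluated at $(t,X(t)+y)$. These functions are $C^1$ in time and of Schwartz class in space, so they are admissible by \eqref{basic}. The linear terms cancel because $\phi$ is a sound wave. We get
\[
\frac{d}{dt}\int(j\cdot\na\phi-q\,\p_t\phi)\,dy=\int\TT:\na^2\phi\,dy+\int y\cdot\na\phi\ \mu(t,dy).
\]
The velocity is continuous and locally of bounded variation on $(0,\infty)$, with $M\dot V=-\int y\,\mu(t,dy)$. With $\phi$ now evaluated at $(t,X(t))$, this gives
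\[
M\frac{d}{dt}(V\cdot\na\phi-\p_t\phi)=M\bigl(\na^2\phi(V,V)-\p_t^2\phi\bigr)-\na\phi\cdot\int y\,\mu(t,dy).
\]
Add the two identities and use
\[
y\cdot\bigl(\na\phi(t,X+y)-\na\phi(t,X)\bigr)=\int_0^1\na^2\phi(t,X+\tau y):y\otimes y\,d\tau .
\]
The result is $\cB(\zeta,\phi)=-\int\zeta'\mathcal M\,dt$, where
\[
\mathcal M(t)=\int(j\cdot\na\phi-q\,\p_t\phi)\,dy+M(V\cdot\na\phi-\p_t\phi)(t,X(t)).
\]
By \eqref{basic}, $j$ is bounded in $L^2+L^1$, while $q$ is bounded in $L^2$. Hence $|\mathcal M|\le C\|\na_{t,x}\phi\|_{L^2\cap L^\infty}$, and \eqref{Hc} follows.
\end{proof}

\section{Sound waves along a supersonic path}\label{sec-waves}

For a radial function $g\in C_c^\infty(\{1<|\xi|<2\})$ write
\[
K_\delta[g](t,x)=\int_{\R^3}e^{i(x\cdot\xi-t\omega_\delta(\xi))}g(\xi)\,d\xi,
\]
so that $\Phi_\delta=-\re K_\delta[h]$.

\begin{lem}\label{kernel}
For $0<\gamma<1$ there is $\delta_0>0$ such that, for $0\le\delta\le\delta_0$ and $|\alpha|\le2$,
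\begin{equation}\label{decay}
|\p_{t,x}^\alpha K_\delta[g](t,x)|\le C(\gamma,g)\Bigl(\frac{\mathbf 1_{\{|x|\le(1+\gamma)|t|\}}}{1+|t|}+\frac1{(1+|t|)^2}\Bigr).
\end{equation}
\end{lem}

\begin{proof}
Choose $\delta_0$ so that $1\le|\na\omega_\delta|\le1+\gamma/2$ for $1\le|\xi|\le2$. If $|x|\le|t|/2$ or $|x|\ge(1+\gamma)|t|$, the gradient of the phase has modulus at least $c(\gamma)(|t|+|x|)$. Two integrations by parts then give the bound $C(1+|t|)^{-2}$.

In the remaining region, integrate first over the spheres $|\xi|=r$. This produces the factor $\sin(r|x|)/(r|x|)$. For $1\le r\le2$, this factor and its derivatives in $x$ are $O((1+|x|)^{-1})$. Since $|x|\ge|t|/2$, the estimate follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P4}]
The functions $\phi_k$ are sound waves because $L\omega_\e(\xi/L)=\omega_{\e/L}(\xi)$. Take $L_0=\max(A,1/\delta_0)$. We claim that, for $|\alpha|\le2$ and all $(t,x)$,
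\begin{equation}\label{claim}
\frac1L\sum_{k\in G}\Bigl|\bigl(\p^\alpha K_{\e/L}[g]\bigr)\Bigl(\frac{t-k}{L},\frac{x-X_k}{L}\Bigr)\Bigr|\le C(\gamma,g).
\end{equation}
The second term in \eqref{decay} clearly makes a bounded contribution. The first contributes at most $C\sum_{k\in J}(L+|t-k|)^{-1}$, where
\[
J=\{k\in G:\ |x-X_k|\le(1+\gamma)|t-k|\}.
\]
Suppose that $J$ is not empty. Let $l\in J$ minimize $|t-l|$, and call the minimum $s$. For $k\in J$, \eqref{sep} gives
\[
(1+2\gamma)(|t-k|-s)-A\le|X_k-X_l|\le(1+\gamma)(|t-k|+s).
\]
Thus $s\le|t-k|\le(5s+A)/\gamma$, and
\[
\sum_{k\in J}\frac1{L+|t-k|}\le\frac{2(5s+A)/\gamma+1}{L+s}\le\frac C\gamma .
\]
This proves \eqref{claim}. With $g=h$ it gives \eqref{sum1}, and also the bound $CL$ for the $L^\infty$ norm in \eqref{sum2}.

For the $L^2$ norm we may replace $\Phi_{\e/L}$ by $K_{\e/L}[h]$. By Plancherel's formula, the square of the norm is at most
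\[
(2\pi L)^3\sum_{k,l\in G'}\Bigl|\bigl((\p_t^2+\Delta)K_{\e/L}[h^2]\bigr)\Bigl(\frac{l-k}{L},\frac{X_l-X_k}{L}\Bigr)\Bigr| .
\]
Apply \eqref{claim} with $g=h^2$ at each point $(l,X_l)$. The expression is at most $CL^4|G'|$.
\end{proof}

\section{Validity of Landau's criterion}\label{sec-landau}

\begin{proof}[Proof of Theorem \ref{main}]
\noindent{\bf Step 1.} A compact space of motions.

Let $\Lambda$ be given by Proposition \ref{P3}. Let $\cY$ be the set of quadruples $z=(\e,V,Q,S)$ in which $\e\in[0,1]$, $V$ and $Q$ are defined a.e.\ on $\R$, $S\ge0$ is a measure on $\R\times\R^3$, and \eqref{Ha} holds on the whole time axis. We use weak-$*$ convergence for $V$ and $Q$, and vague convergence for $S$. The condition $V\otimes V\le Q$ is convex, so $\cY$ is compact and metrizable. The time shift $(\theta z)(t)=z(t+1)$ is a homeomorphism of $\cY$.

For $z\in\cY$, set $X(t)=\int_0^tV$ and define $\cB_z$ by \eqref{B}. Let $\cZ_m$ consist of those $z$ which satisfy \eqref{Hb} and \eqref{Hc} for all $\zeta\ge0$ supported in $(-m,\infty)$. These conditions do not depend on the origin chosen for $X$, since translates of sound waves are sound waves.

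Each $\cZ_m$ is closed. For \eqref{Hb}, this follows from upper semicontinuity of mass on compact sets. For \eqref{Hc}, fix $\zeta$ and the amplitude $g$ in \eqref{wave}. If $z_n\to z$, then $X_n\to X$ locally uniformly, and the corresponding waves converge in the Schwartz class, locally uniformly in time. In view of the mass bound in \eqref{Ha}, both sides of \eqref{Hc} converge. Thus $\cZ=\bigcap_m\cZ_m$ is compact and invariant under $\theta$.

\smallskip
\noindent{\bf Step 2.} An ergodic supersonic motion.

Suppose that the theorem fails for some $\eta$. The speeds are uniformly bounded, so moving the endpoints of a time interval by a bounded amount changes the displacement by a bounded amount. We therefore find free solutions, times $s_n\ge2$ and integers $N_n\to\infty$ with
\[
|X_n(s_n+N_n)-X_n(s_n)|\ge(1+\eta/2)N_n .
\]
Replace $V,Q,S$ by zero for $t\le1$, and move the origin of time to $s_n$. This defines $z_n\in\cY$ such that $\theta^kz_n\in\cZ_m$ for $k\ge m$.

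Following Krylov and Bogolyubov, take a weak limit of the probability measures $N_n^{-1}\sum_{k=0}^{N_n-1}\delta_{\theta^kz_n}$. The limit is invariant under $\theta$, and gives full mass to each closed set $\cZ_m$. The continuous function $z\mapsto X(1)$ has a mean of modulus at least $1+\eta/2$. By the ergodic decomposition, there is an ergodic probability measure $\PP$ on $\cZ$, with expectation $\EE$, such that
\[
v=\EE X(1)\qquad\text{satisfies}\qquad|v|>1 .
\]

Birkhoff's theorem, applied to $\theta$ and $\theta^{-1}$, gives almost surely
\begin{equation}\label{birk}
X(k)=kv+o(|k|)\qquad\text{as }k\to\pm\infty .
\end{equation}
Choose $\gamma\in(0,1)$ with $1+2\gamma<|v|$. For $A$ large enough, the closed set
\[
\mathcal G=\{z:\ |X(k)|\ge(1+2\gamma)|k|-A\ \text{ for all }k\in\Z\}
\]
has probability $p>0$. Put $G(z)=\{k\in\Z:\theta^kz\in\mathcal G\}$. The points $X_k=X(k)$, $k\in G(z)$, satisfy \eqref{sep}. By Birkhoff's theorem again, $G(z)$ almost surely has density $p$ in both directions of time.

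\smallskip
\noindent{\bf Step 3.} The mean pairing vanishes.

Fix $L\ge L_0$ and let $\phi_k$ be given by \eqref{phik}. Choose $0\le\zeta_0\in C_c^\infty((-1,1))$ with $\sum_{m\in\Z}\zeta_0(t-m)=1$, and define
\[
B_k(z)=\mathbf 1_{G(z)}(k)\,\cB_z(\zeta_0,\phi_k).
\]
By \eqref{sum1} and \eqref{Ha}, $\sum_k|B_k|\le C$. Apply \eqref{Hc} to
\[
\zeta=\sum_{m=0}^{N-1}\zeta_0(\cdot-m),\qquad \phi=\sum_{k\in G(z)\cap[0,N)}\phi_k .
\]
Here $\int|\zeta'|\le C$, independently of $N$. Using \eqref{sum2}, we obtain
\[
\Bigl|\sum_{m,k=0}^{N-1}B_{k-m}(\theta^mz)\Bigr|=|\cB_z(\zeta,\phi)|\le CL^2\sqrt N .
\]
Take expectations and divide by $N$. Invariance of $\PP$ gives
\[
\Bigl|\sum_{|k|<N}\Bigl(1-\frac{|k|}{N}\Bigr)\EE B_k\Bigr|\le\frac{CL^2}{\sqrt N}.
\]
Letting $N\to\infty$, we find $\EE\sum_kB_k=0$. In terms of
\[
\Gamma_L=\sum_{k\in G(z)}\na^2\phi_k,\qquad \Xi_L=\sum_{k\in G(z)}\p_t^2\phi_k,
\]
this says that, for every $L\ge L_0$,
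\begin{equation}\label{zero}
\EE\int\zeta_0\,\Gamma_L(t,X(t)+y):dS+M\,\EE\int\zeta_0\,(Q:\Gamma_L-\Xi_L)(t,X(t))\,dt=0 .
\end{equation}

\smallskip
\noindent{\bf Step 4.} The limit of long waves.

Fix $z$ for which \eqref{birk} holds and $G(z)$ has density $p$. Fix also any point $(t,x)$. Then
\[
\Gamma_L(t,x)=\frac1L\sum_{k\in G(z)}\na^2\Phi_{\e/L}\Bigl(\frac{t-k}{L},\frac{x-X(k)}{L}\Bigr).
\]
For fixed $R$ and $|k|\le RL$, the argument equals $-(k/L)(1,v)+o(1)$, uniformly as $L\to\infty$. These terms form a Riemann sum over a set of density $p$, which converges to $p\int_{-R}^R\na^2\Phi_0(s,sv)\,ds$. For $|k|>RL$ and $L$ large, \eqref{birk} gives $|x-X(k)|>(1+\gamma)|t-k|$. By \eqref{decay}, these terms contribute at most $C/R$. The same reasoning applies to $\Xi_L$. Hence
\[
\Gamma_L(t,x)\to p\int_\R\na^2\Phi_0(s,sv)\,ds,\qquad
\Xi_L(t,x)\to p\int_\R\p_t^2\Phi_0(s,sv)\,ds .
\]

The function $v\cdot\xi-|\xi|$ has no critical point on the support of $h$. By the coarea formula and Fourier inversion, the two integrals equal $\int\xi\otimes\xi\,d\mathfrak m$ and $\int|\xi|^2d\mathfrak m$, where
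\[
d\mathfrak m=\frac{2\pi h(\xi)}{|v-\xi/|\xi||}\,d\mathcal H^2\qquad\text{on the cone }\{v\cdot\xi=|\xi|\}.
\]
This is a nonnegative measure, and it is nonzero because $|v|>1$.

By \eqref{sum1}, $\Gamma_L$ and $\Xi_L$ are bounded uniformly in $L,z,t,x$. We may thus use dominated convergence in \eqref{zero}, which gives
\begin{equation}\label{final}
\int\Bigl(\bar S(\xi,\xi)+M\bigl(\bar Q(\xi,\xi)-|\xi|^2\bigr)\Bigr)d\mathfrak m=0,
\end{equation}
with $\bar S=\EE\int\zeta_0\,dS$ and $\bar Q=\EE\int\zeta_0Q\,dt$. The partition of unity and the invariance of $\PP$ give $\int\zeta_0=1$ and $\EE\int\zeta_0V\,dt=v$. By Jensen's inequality, $\bar Q\ge v\otimes v$. On the cone, therefore, $\bar Q(\xi,\xi)\ge|\xi|^2$. On the other hand, $\bar S\ge\Lambda^{-1}\Id$ by \eqref{Hb}. The left side of \eqref{final} is strictly positive, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{defect}]
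In the variable $y=x-X(t)$, the function $\Psi$ solves \eqref{GP} with $a=0$ and $W=0$, so $\mu=0$. The conclusions of Proposition \ref{P3} hold with $M=0$ and $S=\TT\,dy\,dt$, by the same proof. The bound on $V$ and the bound \eqref{Hb} now come from the hypotheses. The preceding argument used only these conclusions and $M\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sub}]
In this proof constants may depend on $\e$. At each time, Sobolev's inequality and $q\in L^2$ allow us to write $\Psi=c(1+u)$, with a constant $|c|=1$ and $\|u\|_{L^6}\le C\sqrt E$. If $u=u_1+iu_2$, then $2u_1=q-|u|^2$, and
\[
j=\e\na\bigl(u_2-u_1u_2-\tfrac13u_2^3\bigr)+\e(q-u_1^2)\na u_2 .
\]
At each point $|u_1|\le|q|$ or $|u_1|\le|u|^2$, so $u_1^4\le|q||u|^3+|u|^6$. Hence $P=\e\int(q-u_1^2)\na u_2$ is an absolutely convergent integral, and
\[
|P|\le E+CE^{3/2}\qquad\text{when }E\le1 .
\]
Choose $e_*>0$ such that $|V_0||P|\le E$ whenever $E\le e_*$.

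Let $\chi\in C_c^\infty(\R^3)$ equal $1$ on the unit ball. For $e\in\R^3$ put $Y_R=\frac12\curl(\chi(x/R)\,e\times x)$. This field is divergence free, uniformly bounded, and equal to $e$ for $|x|\le R$. Moreover $|\na Y_R|\le C/R$. Test the momentum equation with $Y_R(X(t)+y)$ on a bounded time interval, and let $R\to\infty$. The gradient part of $j$ does not contribute, and we find that $MV+P$ is constant.

If $E(0)$ and $E(t)$ are at most $e_*$, the energy inequality now gives
\[
\tfrac M2|V(t)-V_0|^2\le E(0)-E(t)+V_0\cdot\bigl(P(t)-P(0)\bigr)\le2E(0).
\]
It also gives $E(t)\le E(0)+M|V(t)-V_0|$ at all times. Choose $c_0$ with $c_0+3\sqrt{Mc_0}\le e_*$. Then the bound $M|V(t)-V_0|^2\le9E(0)$ implies $M|V(t)-V_0|^2\le4E(0)$. Since $V$ is continuous and $E(0)>0$, the latter bound holds for all $t$.
\end{proof}

\section{The drag on a towed body}\label{sec-towed}

\begin{proof}[Proof of Theorem \ref{towed}]
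Fix $0\le\zeta\in C_c^\infty((0,1))$ with integral $1$, and write $\zeta_T(t)=T^{-1}\zeta(t/T)$.

\smallskip
\noindent{\bf Step 1.} The whole space.

Suppose that $T^{-1}\int_0^TE\,dt$ stays bounded along a sequence $T\to\infty$. Average \eqref{hydro} against $\zeta_T$. By \eqref{basic}, the averages of $q$, $j$ and $\TT$ are bounded in $L^2$, $L^2+L^1$ and $L^1$ respectively, and the terms with time derivatives tend to zero. Testing with $\chi(y)y$ bounds the mass of the average of $\mu$. A subsequence therefore converges to a steady solution of \eqref{hydro}, in which $\TT\ge\frac12\Id$ on the ball. This contradicts Lemma \ref{steady} and proves (i).

\smallskip
\noindent{\bf Step 2.} The flux through the narrowest section.

Now let $\DD$ be the channel. Set $\kappa=(U/(1-b))^{1/3}$ and $\alpha=2\kappa U-U^2-\frac12$. Condition \eqref{choke} says that
\[
g_0=\alpha-\tfrac12(1-b)\kappa^4=\tfrac32\kappa U-U^2-\tfrac12>0 .
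\]
Consider the density $m=j_1+(2\kappa-U)q$. Let $\chi=\chi(y_1)\ge0$ be a test function supported in $\{y_1>0\}$. Then $\chi y_1\mu\ge0$, and \eqref{hydro} gives
\begin{equation}\label{flux}
\frac{d}{dt}\int\chi m\ge\int\Bigl(\chi'\Pi+\frac{\e^2}{4}\chi''\p_1\rho\Bigr).
\end{equation}
Here, with $Z=\e\p_1\Psi+i(\kappa-U)\Psi$,
\[
\Pi=\TT_{11}+2(\kappa-U)j_1+(1-2\kappa U+U^2)q=|Z|^2+\tfrac12\rho^2-\kappa^2\rho+\alpha .
\]
Take $0<r<1$ and $\beta\in C_c^\infty((0,r))$ with $\int\beta^4=1$. For $T\ge1$ choose
\[
\chi(y_1)=\chi_1(y_1/T)\int_{-\infty}^{y_1}\beta^4 .
\]
On $0<y_1<r$ we have $\chi'=\beta^4$. Since $\e\p_1\rho=2\re(\bar\Psi Z)$,
\[
\chi'|Z|^2+\tfrac{\e^2}{4}\chi''\p_1\rho\ge-\e^2\beta^2\beta'^2\rho .
\]
Minimize over $\beta^2\rho$ outside the ball, and use $\rho=0$ inside it. In this region the integrand in \eqref{flux} is at least
\[
\alpha\beta^4-\tfrac12\bigl(\kappa^2\beta^2+\e^2\beta'^2\bigr)^2\mathbf 1_{\Omega}.
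\]
The integral of this expression tends to $\ell^{d-1}g_0$ if we let $\e\to0$ and then $r\to0$. Fix $r$, $\beta$ and $\e_0$ so that it is at least $\frac12\ell^{d-1}g_0$ for all $\e\le\e_0$.

\smallskip
\noindent{\bf Step 3.} Growth of the energy.

By \eqref{basic} and the Cauchy--Schwarz inequality, the region $T<y_1<2T$ contributes at most $CT^{-1}(E+\sqrt{TE})$ in absolute value to the right side of \eqref{flux}. Likewise $|\int\chi m|\le C(E+\sqrt{TE})$. The constants do not depend on $\e$. Integrating \eqref{flux} against $\zeta_T$ gives
\[
\tfrac12\ell^{d-1}g_0\le C\bigl(\mathsf e+\sqrt{\mathsf e}\bigr),\qquad \mathsf e=\frac1{T^2}\int_0^TE\,dt .
\]
Hence $\mathsf e\ge c>0$. Together with the energy inequality, this is \eqref{drag}.

\smallskip
\noindent{\bf Step 4.} Phase slips.

Use the cutoff $\chi_1(y_1/R)$ in \eqref{impulse}. For fixed $t$ the double integral is $O(R^{-1/2})$, so
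\[
I_1(t)=\lim_{R\to\infty}\Bigl[\int\chi_1(y_1/R)\,j_1\,dy\Bigr]_0^t .
\]
Since $\lambda<1$, we also have
\[
|j-u_\lambda|\le\e|\na\Psi|\,\frac{\sqrt\rho\,|q|}{\max(\rho,\lambda^2)}\le\frac{\e|\na\Psi||q|}{\lambda}.
\]
Thus $\|j-u_\lambda\|_{L^1}\le E/\lambda$. The limit \eqref{slips} therefore exists, and
\[
2\pi\e\ell^{d-1}N_\lambda(t)\ge I_1(t)-\frac{E(t)+E(0)}{\lambda}
\ge\Bigl(\frac1U-\frac1\lambda\Bigr)E(t)-\Bigl(\frac1U+\frac1\lambda\Bigr)E(0).
\]
For $U<\lambda$, averaging in time and using \eqref{drag} gives \eqref{sliprate}.
\end{proof}

\appendix

\section{The proof of Proposition \ref{P2}}\label{app}

\begin{proof}[Proof of Proposition \ref{P2}]
Cut off $\Psi_0-1$ at distance $R$, and make the unbounded directions periodic with period $4R$. The energy of the resulting datum $\Psi_0^R$ tends to $E(0)$ as $R\to\infty$. On this torus let $P(\Psi)=\int j$. Equation \eqref{GP} takes the Hamiltonian form $i\e\p_t\Psi=\frac12\mathcal H'(\Psi)$, where $\mathcal H'$ is the real $L^2$ gradient and
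\[
\mathcal H=E+\frac{|P_0-P|^2}{2M}\quad\text{(free case)},\qquad
\mathcal H=E-UP_1\quad\text{(towed case)}.
\]
In the free case, $P_0=MV_0+P(\Psi_0^R)$ and $V=(P_0-P)/M$.

The Galerkin approximations built on the eigenfunctions of the Dirichlet Laplacian conserve $\mathcal H$ and the $L^2$ norm. They are therefore bounded in $H^1$, with time derivatives bounded in $H^{-1}$. A subsequence converges in $C_{\rm loc}([0,\infty);L^2)$, and weakly in $H^1$ at each time. The functional $P$ is continuous under this convergence, and $E$ is lower semicontinuous. The limit $\Psi^R$ thus solves the equation and satisfies $\mathcal H(\Psi^R(t))\le\mathcal H(\Psi_0^R)$. The proof of Proposition \ref{P1} is local, so it applies on the torus. Taking $\chi\equiv1$ in \eqref{impulse} gives $I=P(t)-P(0)$. Hence $\Psi^R$ is a free, respectively towed, solution.

In the free case, $E$ and $V$ are bounded independently of $R$. In the towed case, use \eqref{impulse} with a fixed cutoff. Since $\int|\chi j|\le C(1+E^{3/4})$, we get
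\[
E(t)\le C+CE(t)^{3/4}+C\int_0^t(1+E)\,ds .
\]
Gronwall's lemma bounds $E$ on bounded time intervals, independently of $R$.

Along a subsequence, $V^R\to V$ weakly-$*$, and $\Psi^R\to\Psi$ in $C_{\rm loc}([0,\infty);L^2_{\rm loc})$ and weakly in $H^1_{\rm loc}$ at each time. The limit is a finite energy solution of \eqref{GP}. At each time, $\int\chi j^R\to\int\chi j$ for every test function $\chi$. So every term of \eqref{impulse} passes to the limit, except possibly $\int_0^t\!\int\TT\na\chi$. This term is at most $C(t)\|\na\chi\|_{L^\infty}$, both for $\Psi^R$ and for $\Psi$. The impulses do not depend on $\chi$, and $\|\na\chi\|_{L^\infty}$ can be made arbitrarily small. It follows that $I^R(t)\to I(t)$ for every $t$. Newton's law passes to the limit, and in particular $V^R(t)\to V(t)$. The energy inequalities follow by lower semicontinuity.
\end{proof}

\begin{thebibliography}{99}

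\bibitem{An} P. W. Anderson, Considerations on the flow of superfluid helium, \emph{Rev. Mod. Phys.} 38 (1966).

\bibitem{AC} P. Antonelli and Y. Cacchi\`o, The zero capillarity limit for the Euler--Korteweg system with no-flux boundary conditions, arXiv:2510.27682.

\bibitem{AP} G. E. Astrakharchik and L. P. Pitaevskii, Motion of a heavy impurity through a Bose--Einstein condensate, \emph{Phys. Rev. A} 70 (2004).

\bibitem{AV} C. Audiard and M.-A. Vassenet, On the zero capillarity limit for the Euler--Korteweg system, arXiv:2502.10034.

\bibitem{CR} D. Chiron and F. Rousset, Geometric optics and boundary layers for nonlinear Schr\"odinger equations, \emph{Comm. Math. Phys.} 288 (2009).

\bibitem{Ey} G. L. Eyink, The Josephson--Anderson relation and the classical d'Alembert paradox, arXiv:2103.15177.

\bibitem{FPR} T. Frisch, Y. Pomeau and S. Rica, Transition to dissipation in a model of superflow, \emph{Phys. Rev. Lett.} 69 (1992), 1644.

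\bibitem{FG} J. Fr\"ohlich and Z. Gang, Emission of Cherenkov radiation as a mechanism for Hamiltonian friction, \emph{Adv. Math.} 264 (2014).

\bibitem{FGS} J. Fr\"ohlich, Z. Gang and A. Soffer, Some Hamiltonian models of friction, \emph{J. Math. Phys.} 52 (2011).

\bibitem{GVC} N. Geracitano, F. Viola and V. Citro, Stationary superfluid wakes above the critical velocity, arXiv:2611.37747.

\bibitem{Gra} P. Gravejat, A non-existence result for supersonic travelling waves in the Gross--Pitaevskii equation, \emph{Comm. Math. Phys.} 243 (2003).

\bibitem{Gre} E. Grenier, Semiclassical limit of the nonlinear Schr\"odinger equation in small time, \emph{Proc. Amer. Math. Soc.} 126 (1998).

\bibitem{GZ} G. Gui and P. Zhang, Semiclassical limit of Gross--Pitaevskii equation with Dirichlet boundary condition, arXiv:1911.03241.

\bibitem{Ha} V. Hakim, Nonlinear Schr\"odinger flow past an obstacle in one dimension, \emph{Phys. Rev. E} 55 (1997).

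\bibitem{IK} J. H. Irving and J. G. Kirkwood, The statistical mechanical theory of transport processes. IV, \emph{J. Chem. Phys.} 18 (1950).

\bibitem{KSK} A. Komech, H. Spohn and M. Kunze, Long-time asymptotics for a classical particle interacting with a scalar wave field, \emph{Comm. Partial Differential Equations} 22 (1997).

\bibitem{La} L. D. Landau, The theory of superfluidity of helium II, \emph{J. Phys. USSR} 5 (1941).

\bibitem{Le} T. L\'eger, Scattering for a particle interacting with a Bose gas, \emph{Comm. Partial Differential Equations} 45 (2020).

\bibitem{LW} F. Lin and J. Wei, Superfluids passing an obstacle and vortex nucleation, arXiv:1804.09750.

\bibitem{LZ} F. Lin and P. Zhang, Semiclassical limit of the Gross--Pitaevskii equation in an exterior domain, \emph{Arch. Ration. Mech. Anal.} 179 (2006).

\bibitem{Ma} M. Mari\c s, Nonexistence of supersonic traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity, \emph{SIAM J. Math. Anal.} 40 (2008).

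\bibitem{PNB} C.-T. Pham, C. Nore and M.-\'E. Brachet, Boundary layers and emitted excitations in nonlinear Schr\"odinger superflow past a disk, \emph{Physica D} 210 (2005), 203--226.

\bibitem{Si} T. C. Sideris, Formation of singularities in three-dimensional compressible fluids, \emph{Comm. Math. Phys.} 101 (1985).

\end{thebibliography}

\end{document}
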